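# Simply connected manifolds without periodic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raymond and Schultz asked whether there is a closed simply connected manifold on which no nontrivial finite group acts effectively. We construct smooth examples in every dimension $n\ge 7$, excluding all continuous actions, and show that 7 is the least possible dimension of a smooth example. For $n\ge10$, we realise every finite group as the maximal finite symmetry group of a closed simply connected $n$-manifold. The main tool is an invariant of the Borel construction of a cyclic action, which resembles the mapping torus invariant of Kreck and Su.

## 1. Introduction

Call a manifold *asymmetric* if no nontrivial finite group acts on it effectively and continuously. Equivalently, its homeomorphism group is torsion-free. Raymond and Schultz [BH, p. 260] asked:

> Does there exist a closed simply connected manifold on which no finite group acts effectively? (A weaker question, no involution?)

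The problem is surveyed in [P2]. The best previous results known to us are these.

- Asymmetric manifolds with nontrivial fundamental group go back to Conner–Raymond–Weinberger [CRW].
- Puppe [P1] found simply connected 6-manifolds with no effective *orientation-preserving* action of a nontrivial finite group.
- Kreck [K] claimed that infinitely many of these have no smooth involution. Olbermann [O] showed that they all have one. More generally, he constructed involutions on the simply connected spin 6-manifolds with free, evenly graded cohomology in which all squares of degree-two classes are even.
- The corrected theorem of [K] gives *non-smoothable* simply connected 6-manifolds with no actions *admitting equivariant tubular neighbourhoods*.

Thus the question remained open for continuous actions, and also for smooth actions on smooth manifolds; see [BK, §2]. We answer it in both forms.

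**Theorem A.** *Let $n\ge1$. An asymmetric closed simply connected smooth $n$-manifold exists if and only if $n\ge7$.*

Existence is the case $\Gamma=1$ of the next theorem.

**Theorem B.** *Let $\Gamma$ be a finite group and $n\ge10$, or let $\Gamma=1$ and $n\ge7$. There are infinitely many homotopy types of closed simply connected smooth spin $n$-manifolds $M$, with a free smooth $\Gamma$-action, such that*
$$\operatorname{Homeo}(M)=\mathcal K\rtimes\Gamma ,$$
*where $\mathcal K$, the kernel of the action on $H^2(M;\mathbb Z)$, is torsion-free. Hence a finite group acts effectively on $M$ if and only if it embeds in $\Gamma$.*

The lower bound rests on the following extension of Olbermann's existence result.

**Theorem C.** *Every closed simply connected smooth manifold of dimension 5 or 6 has a smooth orientation-reversing involution.*

Theorems B and C imply Theorem A. Indeed, the only closed simply connected manifolds of dimension 1, 2 or 3 are $S^2$ and $S^3$. Every closed simply connected 4-manifold has an effective continuous $\mathbb Z/p$-action for each prime $p>3$, by Edmonds [E]. We make no claim about smooth actions in dimension 4.

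**Method.** Kreck and Su [KS] start from a degree-four relation $p_1=\sum a_{ij}z_iz_j$ on a manifold $M$. They extend the classes to the mapping torus $M_f$ of a cohomologically trivial diffeomorphism. The failure of the relation there is an invariant in $H^4(M_f,M)\cong H^3(M)$.

If $f$ has prime order, then $M_f$ is the part of the Borel construction $M_G$ lying over the 1-skeleton of the base. We apply a similar construction to the pair $(M_G,M)$ and to quadratic relations among degree-two classes. The manifold is designed so that syzygies between the relations force the relevant invariants to vanish, and this forces $f$ to be the identity. An explicit relation for $p_1$, of the form above, controls the action on $H^2$.

For mapping tori, invariants of purely quadratic relations are the Johnson homomorphisms studied by Hain [H]. The idea that an action deforms the relations of the cohomology ring is Puppe's [P1, P2].

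**Conventions.** Cohomology is integral unless stated otherwise. Since fixed sets may be wild, we use Alexander–Spanier cohomology. In §§2–7 we fix $n\ge7$ and write $n=7+2k$ or $n=8+2k$.

## 2. Two building blocks

### 2.1. A Massey product

Let $a,b\in H^2(X)$ satisfy $a^2=ab=b^2=0$. Choose representing cocycles $\alpha,\beta$ and cochains with $d\xi=\alpha\alpha$ and $d\eta=\alpha\beta$. The Massey product $[\xi\beta-\alpha\eta]$ is well defined modulo $aH^3+H^3b$. Therefore
$$\Theta(a,b)=[\xi\beta-\alpha\eta]\,b\in H^7(X)$$
is well defined and natural. It vanishes if $a=0$ or $b=0$, and $\Theta(-a,-b)=\Theta(a,b)$. (Compare the Bianchi–Massey tensor of [CN].)

Let $N\to S^2\times S^2$ be the pullback of the Hopf bundle $S^7\to S^4$ by a map of degree one. It is simply connected and stably parallelisable. The group $H^2(N)$ has the basis $a,b$ coming from the two factors, and $H^3(N)=H^4(N)=0$.

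**Lemma 1.** *$\Theta(a,b)$ generates $H^7(N)$.*

*Proof.* Choose $\alpha,\beta,\xi$ on the disc bundle $E$. The Euler class is $ab$, so there is a cochain $\eta$ on $E$ with $d\eta=\alpha\beta-\theta$, where $\theta$ is a Thom cocycle vanishing on $N$. Then $d\big((\xi\beta-\alpha\eta)\beta\big)=\alpha\theta\beta$. So the isomorphism $H^7(N)\to H^8(E,N)$ takes $\Theta(a,b)$ to a generator. ∎

### 2.2. A manifold that detects a sign

Put $R=\mathbb Z$ if $n$ is even and $R=\mathbb Z/3$ if $n$ is odd. On a closed oriented manifold, take $u,u'\in H^3$ and an integral class $y$ of the appropriate degree. Define $\langle y;u,u'\rangle\in R$ as follows.

- For $n$ even, it is $\int yuu'$.
- For $n$ odd, assume $3u=3u'=0$. Choose $x\in H^2(-;\mathbb Z/3)$ with integral Bockstein $u$, and take $\int yxu'$.

In the second case, changing $x$ by the reduction of an integral class $z$ has no effect, because $yzu'$ is a torsion class of top degree. In both cases the bracket vanishes if $yu'=0$.

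**Lemma 2.** *There is a closed simply connected spin manifold $C$ of dimension $n-2k$ such that $H^2(C)=\mathbb Z^3$ has a basis $\sigma_i$, $H^3(C)=R^3$ has a basis $u_i$, $H^4(C)=0$, and*
$$\langle\sigma_i;u_j,u_l\rangle=\epsilon_{ijl},$$
*the alternating symbol.*

*Proof.* For $n$ even let $\Sigma=S^3\times S^3$. For $n$ odd let $\Sigma$ be the simply connected spin 5-manifold with $H_2=(\mathbb Z/3)^2$ [B]. The form $\langle1;-,-\rangle$ on $H^3(\Sigma)=R^2$ is unimodular by duality. It is alternating; in the odd case this follows by applying the Bockstein to a product of two degree-two classes.

Let $C_0$ be the connected sum of three copies of $S^2\times\Sigma$, and let $\sigma_i$ come from the $i$th $S^2$. Choose $u_1,u_2,u_3\in H^3(C_0)$ so that on the $i$th summand $u_i$ vanishes and $(u_{i+1},u_{i+2})$ is a symplectic basis. Indices are taken mod 3. The required formula then holds on $C_0$.

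*Even case.* The $u_i$ define a surjection $H_3(C_0)=\mathbb Z^6\to\mathbb Z^3$. Do surgery on three 3-spheres representing a basis of its kernel. The result $C$ has $H_2=H_3=\mathbb Z^3$. The Euler characteristic changes from $-4$ to $2$, so $H^4(C)=0$. The classes $\sigma_i,u_i$ extend over the trace and give bases on $C$.

*Odd case.* The $u_i$ are Bocksteins of classes which, with the $\sigma_i$, define a map
$$C_0\to K(\mathbb Z^3\oplus R^3,2).$$
On $H_2$ it is onto with kernel $R^3$. Do surgery on three 2-spheres generating the kernel. Since $H_3(C_0)=0$, the result has $H_2=\mathbb Z^3\oplus R^3$ and $H_3=\mathbb Z^3$. Three further surgeries on primitive classes kill $H_3$ without changing $H_2$ [KM, §5]. Call the result $C$. Then $H^4(C)\cong H_3(C)=0$. The map extends over both traces and is an isomorphism on $H_2(C)$.

In both cases the brackets are preserved by the bordism. ∎

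## 3. The construction

Fix a closed 4-connected smooth $n$-manifold $Z$ with a free, orientation-preserving smooth $\Gamma$-action. For $\Gamma=1$ take $S^n$. For $n\ge10$, surgery below the middle dimension gives a closed stably parallelisable $n$-manifold with a 5-connected map to $B\Gamma$; take its universal cover.

### 3.1. A graph

Let $D$ consist of the following distinct elements:

- a set $T$ with $k+4$ elements if $n$ is even, and with $k+2$ elements, two of them called $a,b$, if $n$ is odd;
- three elements $t',t'',t'''$ for each $t\in T$;
- a set $S=\{s_1,\dots,s_{k+3}\}$;
- an element $\ell_g$ for each $g\in\Gamma$.

Choose any $d\ge2|D|$; in particular $d\ge24$. Embed $D$ in the cube $\{0,1\}^d$ with pairwise Hamming distances at least 3, for instance as vectors with disjoint two-element supports.

The set of *vertices* is $\mathcal V=\Gamma\times\{0,1\}^d$. We identify the cube with $\{1\}\times\{0,1\}^d$ and call it the *first cube*. Vertices in $\Gamma D$ are *marked*. Vertices outside $\Gamma S$ are *ordinary*.

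The *edges* are the edges of the $|\Gamma|$ cubes, together with the pairs $\{\gamma\ell_1,\gamma g\ell_g\}$ for $\gamma\in\Gamma$ and $g\ne1$. This graph is connected, and $\Gamma$ acts freely on its vertices and edges. Choose positive integers $c_e$ such that $c_e=c_{e'}$ exactly when the edges $e,e'$ lie in the same orbit.

The word *neighbour* always refers to cube edges. Two distinct vertices have at most two common neighbours. Every vertex has at most one marked neighbour, and a marked vertex has none.

### 3.2. The pieces

A *piece* is a closed simply connected spin $n$-manifold $M_\alpha$ with a basis of $H^2$ labelled by distinct vertices. We use four kinds.

1. **Edge pieces.** For each edge $e$, take the sphere bundle of $\xi_e\oplus\mathbb R^{n-6}$ over $S^2\times S^2$. Here $\xi_e$ is a rank 3 bundle pulled back from $S^4$, with $p_1=4c_e$ times the orientation class. The two factors are labelled by the ends of $e$.
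2. **Binomial pieces.** For $t\in T$, take $\big((S^2\times S^2)\#(S^2\times S^2)\big)\times S^{n-4}$. The first summand is labelled $t,t'$ and the second $t'',t'''$.
3. **The top piece.** Take $(S^2)^{k+4}$ for $n$ even and $N\times(S^2)^k$ for $n$ odd, labelled by $T$. In the odd case $a,b$ label the basis of $H^2(N)$.
4. **The sign piece.** Take $C\times(S^2)^k$, labelled by $S$, with $s_i$ labelling $\sigma_i$ for $i\le3$.

We also include the $\Gamma$-translates of the pieces of kinds 2–4. Those of kinds 1 and 2 are called *bundle pieces*.

Two pieces share at most one label, and every labelled class has square zero. An unmarked vertex labels only the pieces of its $d$ cube edges. An ordinary vertex shares a piece with at most one vertex of $\Gamma S$.

### 3.3. Assembly

Let $M'$ be the equivariant connected sum of $Z$ and all the pieces. In each piece choose, equivariantly, classes in $H_2$ dual to the labelled basis. If $e_1,\dots,e_r$ are the classes with a given label, do surgery on 2-spheres representing $e_1-e_2,\dots,e_1-e_r$. Do this for every label.

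The normal bundles are trivial because $M'$ is spin. By general position in $M'/\Gamma$, the surgeries can be done equivariantly. Let $M$ be the result and $W$ the trace. Then $M$ is simply connected and spin, and $\Gamma$ acts freely on it.

Evaluation on the surgery spheres maps $H^2(M')$ onto $H^3(W,M')$. Hence $H^2(W)$ has a basis $\{z_v\}_{v\in\mathcal V}$, where $z_v$ restricts to the sum of the classes labelled $v$. Also $H^i(W)\cong H^i(M')$ for $i\ge3$.

Restriction $H^i(W)\to H^i(M)$ is an isomorphism for $i\le4$. As $W$ is obtained from $M$ by attaching $(n-2)$-cells, only the case $n=7$, $i=4$ needs comment. There $H^5(W,M)\to H^5(W)$ is dual to $H_3(W,M')\to H_3(W,\partial W)$. This map is injective because the surgery spheres are linearly independent in $H_2(M')$.

Thus
$$H^2(M)=\bigoplus_{v\in\mathcal V}\mathbb Zz_v,\qquad H^i(M)=\bigoplus_\alpha H^i(M_\alpha)\quad(i=3,4).$$
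All these classes come from $W$, where products are computed piece by piece. A class in $H^n(W)$ takes the same value on $M$ as on $M'$. We obtain the following properties.

**(P1)** $H^4(M)$ is free. For each edge $e$, evaluation on a section of its piece gives $\varphi_e:H^4(M)\to\mathbb Z$. We have $\varphi_e(z_iz_j)=1$ if $\{i,j\}=e$, and $0$ otherwise. Similarly the binomial piece of $t$ gives $\psi_t$, which is $1$ on $z_tz_{t'}$ and on $z_{t''}z_{t'''}$, and $0$ on all other monomials.

**(P2)** $p_1(M)=\sum_{e=\{i,j\}}4c_e\,z_iz_j$.

**(P3)** The group $H^n(M)$ is generated by
$$\omega=\prod_{t\in T}z_t\quad(n\text{ even}),\qquad \omega=\Theta(z_a,z_b)\prod_{t\in T\setminus\{a,b\}}z_t\quad(n\text{ odd}).$$
Indeed, this expression is defined on $W$ and on the wedge of the pieces. It is a generator on the top piece labelled by $T$, using Lemma 1 in the odd case, and it is zero on every other piece.

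**(P4)** The sign pieces contribute a summand $U=\bigoplus_{\gamma\in\Gamma}U_\gamma$ of $H^3(M)$, with $U_\gamma=R^3$. We have $z_vU=0$ for ordinary $v$. For $n\ge8$, $H^3(M)=U$. For $n=7$, $U$ is the torsion subgroup and $H^3(M)=U\oplus\bigoplus\mathbb Zy_\alpha$, with one $y_\alpha$ for each bundle piece. Here $z_vy_\alpha=0$ unless $v$ labels $M_\alpha$.

**(P5)** For $i\le3$, the form
$$\beta_i^\gamma(u,u')=\langle z_{\gamma s_i}z_{\gamma s_4}\cdots z_{\gamma s_{k+3}};u,u'\rangle$$
on $U$ is the form $\langle\sigma_i;-,-\rangle$ applied to the $U_\gamma$-components. Consequently, if $u\in U$ and, for each $\gamma$, $z_{\gamma s_i}u=0$ for at least two values of $i\le3$, then $u=0$.

## 4. The action on cohomology

**Proposition 3.** *Every homeomorphism $f$ of $M$ acts on $H^2(M)$ like an element of $\Gamma$.*

*Proof.* **Step 1: $f^*$ is a signed permutation.** For $z\in H^2(M)$, let $r(z)$ be the rank of multiplication by $z$ from $H^2$ to $H^4$. Counting the vertices that share a piece with $v$ gives
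$$r(z_v)\le d+|D|<2d-2 .$$

Suppose $z$ has nonzero coefficients at distinct vertices $i,j$. Let $A$ be the set of vertices, other than $i$ and $j$, that are neighbours of $i$ or $j$. Then $|A|\ge2d-2$. For $h\in A$ choose a cube edge $e(h)$ joining $h$ to $i$ or $j$. The matrix $\big(\varphi_{e(h)}(zz_{h'})\big)_{h,h'\in A}$ is diagonal with nonzero diagonal entries, so $r(z)\ge2d-2$.

Since $f^*$ preserves $r$, we get $f^*z_v=\varepsilon_vz_{\pi(v)}$ for a permutation $\pi$ and signs $\varepsilon_v$.

**Step 2: $f^*\in\pm\Gamma$.** Rational Pontryagin classes are topological invariants (Novikov), and $H^4(M)$ is free. So $f^*p_1=p_1$. Applying the $\varphi_e$ to (P2) shows that $\pi$ takes each edge $\{i,j\}$ to an edge in the same $\Gamma$-orbit, and that $\varepsilon_i\varepsilon_j=1$.

Each vertex is the common end of two cube edges, so $\pi$ preserves the cube coordinate. Hence $\pi(v)=g_vv$ for a unique $g_v\in\Gamma$. Both $g_v$ and $\varepsilon_v$ are constant along edges, and therefore constant.

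**Step 3: the sign is $+1$.** Otherwise, after composing with an element of $\Gamma$, we have $f^*=-1$ on $H^2$. By (P3), $f$ has degree $(-1)^k$. The product defining $\beta^1_i$ has $k+1$ factors, so
$$\beta_i^1(f^*u,f^*u')=-\beta_i^1(u,u')\qquad(i=1,2,3).$$
Thus $f^*$ preserves the common radical of these forms and induces an automorphism $A$ of the quotient $U_1=R^3$. The three forms are a basis of the alternating forms on $R^3$, so $\bigwedge^2A=-\mathrm{id}$. Taking determinants gives $(\det A)^2=-1$. This is impossible in $\mathbb Z$ and in $\mathbb Z/3$. ∎

So $\operatorname{Homeo}(M)=\mathcal K\rtimes\Gamma$. To prove that $\mathcal K$ is torsion-free, **suppose from now until the end of §7 that $f\in\mathcal K$ has prime order $p$**, and put $G=\langle f\rangle$. By (P3), $f$ preserves orientation.

**Lemma 4.** *$f$ acts trivially on $H^4(M)$. If $n=7$, it fixes every $y_\alpha$.*

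*Proof.* If $n\ne8$, products of degree-two classes span $H^4(M)$.

Let $n=8$, and let $I\subset H^4(M;\mathbb Q)$ be the span of these products. In each bundle piece, $I$ is an isotropic line in a nondegenerate plane. In the other pieces it is all of $H^4$. Hence $I^\perp\subset I$. So $f^*$ is trivial on $I$ and on $H^4/I\cong(I^\perp)^*$. Having finite order, it is trivial.

Let $n=7$. By duality $f^*$ is trivial on $H^3/U$, so $u=f^*y_\alpha-y_\alpha$ lies in $U$. At most one vertex of $\Gamma S$ labels $M_\alpha$. For every other $s\in\Gamma S$ we have $z_sy_\alpha=0$, and hence $z_su=0$. By (P5), $u=0$. ∎

## 5. An invariant of a periodic map

### 5.1. Relations

Map each piece $M_\alpha$ to a space $Y_\alpha$ as follows.

- A bundle piece projects to its 4-dimensional base.
- A top piece maps identically to itself.
- A sign piece maps to $(\mathbb{CP}^\infty)^{k+3}$ by its labelled classes.

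These maps are isomorphisms on $H^2$. All $H^3(Y_\alpha)$ vanish, and $H^5(Y_\alpha)=0$ except possibly for top pieces.

We obtain a map $M'\to\bigvee Y_\alpha$ collapsing the summand $Z$. Attach 3-cells along the images of the surgery spheres, and call the result $B$. The map extends over $W$ and so gives $M\to B$. As in §3.3,
$$H^2(B)=H^2(M),\qquad H^3(B)=0,\qquad H^i(B)=\bigoplus_\alpha H^i(Y_\alpha)\quad(i\ge4).$$

Let $P=(\mathbb{CP}^\infty)^{\mathcal V}$, with $H^*(P)=\mathbb Z[X_v:v\in\mathcal V]$. The classes $z_v$ define $B\to P$, which we treat as an inclusion by means of its mapping cylinder. Since $H^3(B)=0$,
$$Q:=H^4(P,B)=\ker\big(H^4(P)\to H^4(B)\big)$$
is a group of quadratic polynomials.

Call a pair $\{i,j\}$, possibly with $i=j$, *null* if $X_iX_j\in Q$. Two vertices that share no piece form a null pair. So do $\{t,t\}$ and $\{t,t''\}$ for $t\in T$, and $\{a,b\}$ when $n$ is odd. The group $Q$ also contains
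$$q_t=X_tX_{t'}-X_{t''}X_{t'''}\qquad(t\in T).$$

### 5.2. The invariant

Let $G$ act freely and linearly on $S^{2m+1}$, with $m>n$. Let $\Lambda$ be the quotient lens space, with one cell in each dimension. Consider the bundle
$$M\longrightarrow M_G=(M\times S^{2m+1})/G\longrightarrow\Lambda .$$
Since $H^1(M)=0$ and $H^3(\Lambda)=0$, each invariant class $z_v$ extends to some $\bar z_v\in H^2(M_G)$. We extend the notation $z\mapsto\bar z$ linearly.

The map $M\to B\subset P$ therefore extends to a map of pairs $(M_G,M)\to(P,B)$. Pulling back defines
$$J:Q\longrightarrow H^4(M_G,M).$$
The image of $J(q)$ in $H^4(M_G)$ is $q(\bar z)$.

Consider a polynomial identity $\sum_rX_{v_r}q_r=0$ with $q_r\in Q$. Call it an *admissible syzygy* if each term $X_{v_r}q_r$ becomes zero when the variables outside $\Gamma T$ are set to zero.

**Lemma 5.** *An admissible syzygy gives $\sum_r\bar z_{v_r}J(q_r)=0$ in $H^6(M_G,M)$.*

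*Proof.* It suffices to show that $\sigma=\sum X_{v_r}q_r$ vanishes in $H^6(P,B)$. It vanishes in $H^6(P)$, so $\sigma=\delta\mu$ for some $\mu\in H^5(B)$.

Let $Y\subset B$ be the wedge of the top pieces and let $P'=(\mathbb{CP}^\infty)^{\Gamma T}$. We may take $B\to P$ to send $Y$ into $P'$. Since $H^3(Y)=0$, the group $H^4(P',Y)$ injects into the polynomial ring $H^*(P')$. By admissibility, one factor of each term of $\sigma$ restricts to zero. Thus $\delta(\mu|_Y)=0$ in $H^6(P',Y)$.

As $H^5(P')=0$, we get $\mu|_Y=0$. Finally $H^5(B)=H^5(Y)$, so $\mu=0$. ∎

### 5.3. Its layers

Filter $(M_G,M)$ by the skeleta of $\Lambda$. In the resulting spectral sequence **the zeroth column vanishes**. With $\nu=1+f^*+\dots+(f^*)^{p-1}$, we have
$$E_2^{1,j}=\ker\big(\nu|H^j(M)\big),\qquad E_2^{2,j}=E_2^{4,j}=H^j(M)^G/\nu H^j(M).$$
No differential $d_r$ with $r\ge2$ enters columns 1 or 2. Multiplication by $\bar z_v$ is a map of spectral sequences, given on $E_2$ by multiplication by $z_v$.

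Let $\tau\in H^2(M_G,M)$ be pulled back from the generator of $H^2(\Lambda,*)=\mathbb Z/p$ dual to the 2-cell. We also write $\tau$ for its image in absolute cohomology.

Let $K(q)\in H^3(M)$ be the term of $J(q)$ in column 1. It is the restriction of $J(q)$ to $H^4(M_f,M)$, that is, the mapping torus invariant of the relation $q$. If $K(q)=0$, then, since $H^1(M)=0$,
$$J(q)\equiv\tau\,\overline{L(q)}\pmod{\mathbb Z\tau^2}$$
for a unique $L(q)\in H^2(M)/p$.

Take leading terms in Lemma 5. For an admissible syzygy we obtain
$$\sum_r z_{v_r}K(q_r)=0\quad\text{in }H^5(M).\tag{1}$$
If all the $K(q_r)$ vanish, then Lemma 4 gives
$$\sum_r z_{v_r}L(q_r)=0\quad\text{in }H^4(M)/p.\tag{2}$$
The last layer is controlled by the next lemma.

**Lemma 6.** *If $z\in H^2(M)/p$ and $\tau^2\bar z\in\mathbb Z\tau^3$ in $H^6(M_G,M)$, then $z=0$.*

*Proof.* We must show that no nonzero differential enters $E^{4,2}$. By Lemma 4, $\nu$ is multiplication by $p$ on the free group $H^4(M)$, so $E_2^{1,4}=0$. This leaves $d_2:E_2^{2,3}\to E_2^{4,2}$.

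By (P4) and Lemma 4, its source is generated by invariant elements of $U$ and, if $n=7$, the $y_\alpha$. Let $y$ be such a generator and let $v$ be any vertex. By (P4), $v$ has a neighbour $h$ with $z_hy=0$. Then $z_h\,d_2y=0$ in $E_2^{4,4}=H^4(M)/p$. Applying $\varphi_{\{h,v\}}$ shows that the coefficient of $z_v$ in $d_2y$ is zero. ∎

## 6. The relations survive equivariantly

**Proposition 7.** *There are extensions $\zeta_t\in H^2(M_G)$ of $z_t$, for $t\in T$, such that $\zeta_t^2=0$ for all $t\in T$, and $\zeta_a\zeta_b=0$ if $n$ is odd.*

*Proof.* For a null pair, write $J_{ij},K_{ij},L_{ij}$ for the invariants of $X_iX_j$. If $\{i,j\}$ and $\{i,h\}$ are null, we have the syzygy
$$X_h\cdot(X_iX_j)=X_j\cdot(X_iX_h).\tag{3}$$
It is admissible unless $i,j,h$ all lie in $\Gamma T$. For $t\in T$ we also have the admissible syzygies
$$X_h\cdot q_t=X_{t'}\cdot(X_tX_h)-X_{t'''}\cdot(X_{t''}X_h),\tag{4}$$
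whenever $\{t,h\}$ and $\{t'',h\}$ are null. This includes $h=t$.

**Step 1: $K_{ij}=0$ for null pairs of ordinary vertices, and $K(q_t)=0$.**

Every $K(q)$ lies in $U$. This is clear for $n\ge8$. For $n=7$ it holds because $\nu K(q)=0$ and $\nu$ is multiplication by $p$ on the free group $H^3/U$.

Let $i,j$ be ordinary. For all but at most one $s\in\Gamma S$, the pair $\{i,s\}$ is null. For these $s$, equations (1), (3) and (P4) give
$$z_sK_{ij}=z_jK_{is}=0 .$$
So $K_{ij}=0$ by (P5). The same argument, using (4) with $h=s$, gives $K(q_t)=0$.

**Step 2: for these pairs, $L_{ij}$ lies in the span of $z_i$ and $z_j$.**

Let $v\notin\{i,j\}$. Choose an unmarked neighbour $h$ of $v$ that is different from $i,j$ and is not a neighbour of $i$. At most five of the $d$ neighbours are excluded. Then $\{i,h\}$ is null, and (2) and (3) give $z_hL_{ij}=z_jL_{ih}$.

Apply $\varphi_{\{h,v\}}$. The left side gives the coefficient of $z_v$ in $L_{ij}$, and the right side gives zero.

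From now on all vertices are ordinary vertices of the first cube.

**Step 3: there are $\lambda_i\in\mathbb Z/p$ such that, for null pairs with $i\ne j$,**
$$L_{ij}=\lambda_iz_j+\lambda_jz_i.\tag{5}$$

Fix $i$, and let $A_i$ be the set of $j\ne i$ such that $\{i,j\}$ is null. We must show that the coefficient of $z_j$ in $L_{ij}$ is independent of $j\in A_i$.

Suppose $j,h\in A_i$ are neighbours. One of them is unmarked, so (3) is admissible. Applying $\varphi_{\{j,h\}}$ to $z_hL_{ij}=z_jL_{ih}$ shows that the two coefficients agree. It remains to see that $A_i$ is connected by cube edges.

Choose cube coordinates with $i=0$. The set $A_i$ contains all unmarked vertices of weight at least 2, and no vertex of smaller weight. A vertex of weight between $2$ and $d-2$ has at least two neighbours of greater weight, and one of them is unmarked. The vertex of weight $d$ also has an unmarked neighbour. So every element of $A_i$ is joined within $A_i$ to one of weight $d-1$. Any two vertices of weight $d-1$ have two common neighbours, and one of these is unmarked. Hence $A_i$ is connected.

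**Step 4: (5) also holds for $i=j=t\in T$.**

By Step 2, $L_{tt}=\mu z_t$ for some $\mu$. Let $\rho$ be the coefficient of $z_{t'}$ in $L(q_t)$.

Use (4) with $h=t$ in (2), and apply $\psi_t$. By (5), this gives $\rho=\mu-\lambda_t$.

Now let $h$ be a neighbour of $t'$. It is unmarked and is not a neighbour of $t$ or $t''$, so (4) applies. Applying $\varphi_{\{h,t'\}}$ gives $\rho=\lambda_t$.

Thus $\mu=2\lambda_t$, as required. No division has been used, so this includes $p=2$.

**Step 5: the constant terms vanish.**

Put $\zeta_i=\bar z_i-\lambda_i\tau$. For the pairs satisfying (5), write
$$J_{ij}=\tau(\lambda_i\bar z_j+\lambda_j\bar z_i)+(\kappa_{ij}-\lambda_i\lambda_j)\tau^2,\qquad\kappa_{ij}\in\mathbb Z/p .$$
In absolute cohomology this says $\zeta_i\zeta_j=\kappa_{ij}\tau^2$.

Let $\{i,j\}\subset T$ be null, and choose an unmarked $h\in A_i$. The absolute class $\bar z_i\bar z_h$ is the image of $J_{ih}$. Substituting it gives, modulo $\mathbb Z\tau^3$,
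$$\bar z_hJ_{ij}\equiv\lambda_i\tau\,\bar z_h\bar z_j+\tau^2\big(\kappa_{ij}\bar z_h+\lambda_j\lambda_h\bar z_i\big).$$
The same formula holds with $j$ and $h$ exchanged. By Lemma 5 the two left sides are equal. Therefore
$$\tau^2(\kappa_{ij}\bar z_h-\kappa_{ih}\bar z_j)\in\mathbb Z\tau^3 .$$
Since $h\ne j$, Lemma 6 gives $\kappa_{ij}=0$. ∎

## 7. Proof of Theorem B

By Proposition 7, the formula (P3) with $\zeta_t$ in place of $z_t$ defines a class $\bar\omega\in H^n(M_G)$. It restricts to $\omega$ on $M$.

Let $F$ be the fixed set of $f$. It is a proper closed subset of $M$, possibly empty. By duality,
$$H^n(F)\cong H_0(M,M\setminus F)=0 .$$

Consider $F\times\Lambda\subset M_G$. We have
$$H^2(F\times\Lambda)=H^2(F)\oplus H^0(F;\mathbb Z/p)\,\tau .$$
For $x\in F$, the class $\zeta_t$ restricts on $\{x\}\times\Lambda$ to some $c(x)\tau$. From $\zeta_t^2=0$ we get $c(x)^2=0$ in $\mathbb Z/p$, so $c(x)=0$. Hence $\zeta_t|_{F\times\Lambda}$ is the pullback of $z_t|_F$. By naturality of products and of $\Theta$, the class $\bar\omega|_{F\times\Lambda}$ is the pullback of $\omega|_F$, which is zero.

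So $\bar\omega$ comes from $H^n_c\big(M_G\setminus(F\times\Lambda)\big)$. This open set is an $S^{2m+1}$-bundle over $(M\setminus F)/G$. Since $2m+1>n$, the projection induces an isomorphism on $H^n_c$.

Restrict to the fibre $M$. We see that $\omega$ is the image of a class in $H_c^n(M\setminus F)$ pulled back along
$$M\setminus F\longrightarrow(M\setminus F)/G .$$
This is a $p$-fold covering of oriented manifolds, so $p$ divides $\int_M\omega=\pm1$, a contradiction.

Thus $\mathcal K$ is torsion-free. Finally $b_2(M)=2^d|\Gamma|$, and $d$ can be arbitrarily large, so there are infinitely many homotopy types. ∎

## 8. Proof of Theorem C

Give $S^2=\mathbb{CP}^1$ the involution of complex conjugation.

**Lemma 8.** *Let $X$ be a smooth manifold of dimension 5 or 6 with a smooth involution whose fixed set has codimension 3. Surgery on an equivariantly embedded $S^2$ with trivial normal bundle can be done equivariantly.*

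*Proof.* The normal bundle has rank $r=3$ or $4$, and its $(-1)$-eigenbundle over the equator has rank 2. Trivialise the bundle over a hemisphere. Its equivariant isomorphism class is then determined by a loop in $\mathrm{Gr}_2(\mathbb R^r)$. This Grassmannian has fundamental group $\mathbb Z/2$, so there are at most two classes.

One class is a product bundle. The other is the sum of a product bundle and $\mathcal O(1)$ with its conjugation, and it has $w_2\ne0$. So the normal bundle is equivariantly a product. The linear involution on $S^2\times S^{r-1}$ extends over $D^3\times S^{r-1}$. ∎

We also use equivariant connected sums at points where the fixed set has codimension 3. These can be formed for either orientation of each summand, since the local model has an equivariant reflection.

### 8.1. Dimension 5

We use Barden's classification [B] of closed simply connected smooth 5-manifolds. The torsion of $H_2$ has the form $A\oplus A$ or $A\oplus A\oplus\mathbb Z/2$. Every such manifold is a connected sum of:

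- $S^5$, $SU(3)/SO(3)$, and the two $S^3$-bundles over $S^2$;
- the unique spin manifold with $H_2=(\mathbb Z/m)^2$, for $m\ge2$;
- the unique non-spin manifold with $H_2=(\mathbb Z/m)^2$, for $m=2^j\ge2$.

It suffices to give each an involution with a 2-dimensional fixed component. This is clear for $S^5$. On $SU(3)/SO(3)$ use $g\mapsto\Delta\bar g\Delta$ with $\Delta=\mathrm{diag}(1,-1,-1)$. Its derivative at the base point fixes a plane. On the sphere bundles $E_\varepsilon=S(\mathcal O(\varepsilon)\oplus\mathbb C)$, for $\varepsilon=0,1$, use conjugation.

For the remaining manifolds, choose a conjugation-equivariant section $s$ of $\mathcal O(\varepsilon)$ that is nonzero at $0$ and $\infty$. Send $z\in\mathbb{CP}^1$ to the unit vector over $z^m$ in the direction
$$\big(s(z^m),\ z/(1+|z|^2)\big).$$
This is an equivariant embedding representing $m$ times a generator of $H_2(E_\varepsilon)$. Its normal bundle is trivial when $\varepsilon m$ is even, so Lemma 8 applies.

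The result of surgery is simply connected, and it is spin exactly when $\varepsilon=0$. The sphere has intersection number $m$ with a fibre, so the new $H_2$ is an extension of $\mathbb Z/m$ by $\mathbb Z/m$. Its order is a square, so it has the form $A\oplus A$. It has two generators, so it is $(\mathbb Z/m)^2$. This gives all the remaining summands.

### 8.2. Dimension 6

Call a closed simply connected smooth 6-manifold $X$ *good* if it has a smooth involution such that:

- the fixed set $F$ is a connected 3-manifold;
- $H_2(X)$ is generated by equivariant maps $S^2\to X$.

Equivariant spheres are doubles of discs with boundary in $F$, and doubling is a homomorphism $\pi_2(X,F)\to H_2(X)$. So every class in $H_2$ of a good manifold is represented equivariantly.

Products of complex projective spaces of total real dimension 6 are good, by complex conjugation. So is the flag threefold. The manifold $S^3\times S^3$ is good, by exchanging the factors. Connected sums of good manifolds are good. We show that every $X$ is good.

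**Step 1: surgery on 2-spheres preserves goodness.**

Represent the surgery classes, together with generators of $H_2(X)$, by doubles of discs. Make the boundaries an embedded link in $F$, and let the discs leave $F$ along normal geodesics of an invariant metric. By general position their interiors miss $F$ and embed disjointly in the quotient of $X\setminus F$. The doubles are then disjoint equivariantly embedded spheres.

Homotopic embeddings of a closed surface in a 6-manifold are isotopic, and $\pi_2(SO(4))=0$. So Lemma 8 realises the given surgeries equivariantly. The fixed set changes by surgery on a link and stays connected. The remaining spheres generate the new $H_2$.

**Step 2: reduction to torsion-free homology.**

Represent generators of the torsion of $H_3(X)$ by disjoint embedded 3-spheres. This is possible by the Hurewicz theorem and the Whitney trick, since their intersection numbers vanish. Their normal bundles are trivial. Let $X'$ be the result of surgery on them.

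The trace has third homology $H_3(X)/\text{torsion}$, and $H_3(X')$ injects into it. By duality, $X'$ has torsion-free homology. It is simply connected, and $X$ is obtained from it by surgery on 2-spheres. By Step 1 we may assume that $X$ has torsion-free homology.

Wall [W] and Jupp [J] classify such oriented manifolds by $H^2$, $b_3$, $w_2$ and the forms
$$\mu(x,y,z)=\int xyz,\qquad \mathfrak p(x)=\int p_1x .$$

A *block* is a good oriented manifold $Y$ with $H_3(Y)=0$, together with a homomorphism $H^2(X)\to H^2(Y)$ whose mod 2 reduction takes $w_2(X)$ to $w_2(Y)$. We pull back the forms of a block to $H^2(X)$. Reversing its orientation negates them.

**Step 3: $(\mu_X,\mathfrak p_X)$ is a sum of forms of blocks.**

Suppose first that $X$ is spin. By [W], spin manifolds satisfy
$$\mu(x,x,y)\equiv\mu(x,y,y)\pmod 2,\qquad \mathfrak p(x)\equiv4\mu(x,x,x)\pmod{24}.$$
Let $e_i$ be a basis of $H_2(X)$. Write $[v]$ for the block $\mathbb{CP}^3$ whose line maps to $v\in H_2(X)$ under the dual homomorphism. Write $[v_1,v_2,v_3]$ for the analogous block $(S^2)^3$. Subtract multiples of blocks in the following order.

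1. Use $[e_i,e_j,e_l]$ to kill $\mu_{ijl}$ for distinct indices.
2. Use $[e_i+e_j]$ and $[e_i,e_i,e_j]$ to kill $(\mu_{iij},\mu_{ijj})$. They contribute $(1,1)$ and $(2,0)$.
3. Use $[e_i]$ and $[e_i,e_i,e_i]$ to kill $(\mu_{iii},\mathfrak p_i)$. They contribute $(1,4)$ and $(6,0)$.

The congruences persist at each stage, and they say exactly that stages 2 and 3 are possible.

Now suppose that $X$ is not spin. Choose a basis $x_0,\dots,x_r$ of $H^2(X)$ with $x_0\equiv w_2$. There is an almost complex structure with $c_1=x_0$ [W, Theorem 9].

The classes $x_1,\dots,x_r$ define an element of $MU_6\big((\mathbb{CP}^\infty)^r\big)$. This group is generated by maps from products of projective spaces and from the flag threefold. Indeed, products of projective spaces form an $MU_*$-basis of the bordism module, and $MU_*$ is generated through dimension 6 by $\mathbb{CP}^1,\mathbb{CP}^2,\mathbb{CP}^3$ and the Milnor hypersurface $H_{2,2}$ [S].

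Make each such $Y$ a block by sending $x_0$ to $c_1(Y)$. Since $p_1=c_1^2-2c_2$, all values of $\mu$ and $\mathfrak p$ are characteristic numbers. This proves Step 3.

**Step 4: conclusion.**

Take blocks $Y_\alpha$ as in Step 3. By adding pairs of oppositely oriented blocks, we can make $\bigoplus H_2(Y_\alpha)\to H_2(X)$ surjective. Use $\mathbb{CP}^3$ for a class on which $w_2$ vanishes, and $\mathbb{CP}^2\times S^2$ for a class on which it does not.

The class $w_2$ vanishes on the kernel of this surjection. So we can do surgery on 2-spheres representing a basis of the kernel in $\#_\alpha Y_\alpha$. The result $X_0$ is good by Step 1. It has $H_2(X_0)=H_2(X)$, and an Euler characteristic count gives $b_3(X_0)=0$. Using the trace, we see that its invariants $w_2,\mu,\mathfrak p$ are those of $X$.

By the Wall–Jupp classification, $X$ is the connected sum of $X_0$ and copies of $S^3\times S^3$. So $X$ is good.

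In both dimensions the involution has a fixed component of codimension 3, so it reverses orientation. ∎
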